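# The Chen–Ngô conjecture for all reductive groups and all dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Chen and Ngô conjectured that every spectral datum on a smooth projective variety comes from a $G$-Higgs bundle. We determine all pairs $(G,d)$ for which this holds on every $d$-dimensional variety. On surfaces it holds exactly when $G$ is of type $A$ and its centre has an odd number of components. In dimension at least three it holds exactly when all simple factors are of type $A_1$ and the centre is connected. In particular, it fails for $GL_3$ on a threefold.

## 1. Introduction

We work over $\mathbb C$. Let $G$ be a connected reductive group with Lie algebra $\mathfrak g$, maximal torus $T$, Cartan subalgebra $\mathfrak t$ and Weyl group $W$. A *$G$-Higgs bundle* on a smooth projective variety $X$ is a $G$-bundle $E$ with a section $\theta$ of $\operatorname{ad}E\otimes\Omega_X$ such that $\theta\wedge\theta=0$. Evaluating invariant polynomials on $\theta$ gives a homomorphism of graded algebras
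$$b:\mathbb C[\mathfrak g]^G=\mathbb C[\mathfrak t]^W\longrightarrow\bigoplus_k H^0(X,\operatorname{Sym}^k\Omega_X).$$

A graded homomorphism $b$ between these algebras is a *spectral datum* if at every $x\in X$ it is evaluation at some $\lambda_x\in\mathfrak t\otimes T_x^*X$. It is *generically regular* if $\alpha(\lambda_x)\ne0$ for general $x$ and all roots $\alpha$. Spectral data are the points of the spectral base of Chen and Ngô [CN]. They showed that every Higgs bundle gives a spectral datum, and conjectured the converse [CN, Conjecture 5.2]:

> **CN$(G,d)$.** On every smooth projective variety of dimension $d$, every spectral datum comes from a $G$-Higgs bundle.

### Previous results

For $d=1$ the statement follows from the Hitchin section [Hi2]. It is also known in the following cases:

- $GL_n$ with $d=2$, by Chen–Ngô [CN] for generically regular data and Song–Sun [SS] in general;
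- $GL_2$ with any $d$, by He–Liu [HL];
- $SL_n$ with $n$ odd and $d=2$, by Sheshmani–Wang–Xia [SWX].

Special classes of varieties are treated in [CN, Hu, PW, SWX].

He, Liu and Zhang [HLZ] recently found counterexamples. They proved that CN$(SL_2,d)$ fails for $d\ge2$, and that for each $d\ge9$ the statement CN$(GL_n,d)$ fails for some $n$ with $3\le n\le44$. They note that the conjecture for $GL_n$ might still hold in low rank or low dimension.

### New results

**Theorem A.** *CN$(G,d)$ holds if and only if one of the following is true:*

1. *$d=1$;*
2. *$d=2$, every simple factor of $G$ is of type $A$, and $\pi_0(Z(G))$ has odd order;*
3. *$d\ge3$, every simple factor of $G$ is of type $A_1$, and $Z(G)$ is connected.*

*In every other case there is a generically regular counterexample.*

Thus CN$(GL_n,d)$ holds if and only if $n\le2$ or $d\le2$. On surfaces the conjecture fails for $SL_{2n}$, for $Sp_{2n}$, for $SO_n$ with $n\ge4$, and for every exceptional group.

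The counterexamples on threefolds rest on a result in commutative algebra.

**Theorem B.** *There is a complete normal local domain, finite of degree three over $\mathbb C[[x_1,x_2,x_3]]$, with no maximal Cohen–Macaulay module of rank one.*

Both the degree and the dimension are minimal, since normal surfaces and normal double covers of smooth germs are Cohen–Macaulay. Higher-dimensional rings without rank one maximal Cohen–Macaulay modules are due to Ma [Ma]. Three-dimensional rings without any maximal Cohen–Macaulay module have recently been announced [SCM]. We do not use them; the point of Theorem B is the degree.

### Method

Sheinman [Sh] reconstructs orthogonal and symplectic Lax matrices from a spectral curve with an involution $\sigma$. He pairs the values of the Baker–Akhiezer function at $Q$ and $\sigma Q$, and orthogonalizes or skew-orthogonalizes while controlling orders of vanishing. The underlying Prym geometry goes back to Hitchin [Hi1].

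In §4 we turn this pairing into an obstruction. On a surface, the spectral datum prescribes the divisor of the pairing and the group prescribes its symmetry. We arrange that the two are incompatible. One construction, of Godeaux–Serre type, handles all the groups excluded in (2). It uses a Noether–Lefschetz theorem, as does the $SL_2$ case in [HLZ].

In §6 we follow the strategy of [HLZ]: an exact one-form, an elliptic curve and a Kawamata cover. Their construction adds variables and can double the rank. Ours preserves both the dimension and the rank. The positive part of Theorem A, in §3, is a short extension of [SS, HL, SWX].

## 2. Three elementary facts

**(F1)** Let $\pi:Y\to X=Y/\Gamma$ be a finite Galois cover, with $X$ smooth. Suppose $\lambda\in\mathfrak t\otimes H^0(Y,\pi^*\Omega_X)$ satisfies $\gamma^*\lambda\in W\lambda$ for all $\gamma\in\Gamma$. Then the invariant polynomials in $\lambda$ descend to $X$ and define a spectral datum $b_\lambda$.

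**(F2)** Suppose $(E,\theta)$ has datum $b_\lambda$, and let $V$ be a representation of $G$. The joint eigenvalues of $\theta$ on the associated bundle are the forms $\mu(\lambda)$, where $\mu$ runs over the weights of $V$ with multiplicity. Indeed, the characteristic polynomial of $\theta(v)$ is $\prod_\mu(\tau-\mu(\lambda)(v))$ for every tangent vector $v$, and factorization into linear forms in $(\tau,v)$ is unique. In a local trivialization of $E$, the same holds for a representation of a simple factor of $\mathfrak g$.

**(F3)** A generically regular counterexample on $X$ pulls back to one on $X\times\mathbb P^k$, because Higgs bundles restrict to $X\times\{\mathrm{pt}\}$.

## 3. The positive cases

**Lemma 3.1.** *Let $b$ be a $GL_n$ spectral datum on $X$, and let $m$ be a positive odd integer. Suppose that $\dim X=2$, or that $n=2$ and $m=1$. Then $b$ comes from a Higgs bundle whose determinant is an $m$-th power.*

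*Proof.* The pointwise condition defining spectral data is closed [CN, Theorem 4.1], so it also holds at the geometric generic point. There $b$ is a Galois-stable multiset of $n$ covectors. For each Galois orbit, repeated according to its multiplicity, normalize $X$ in the field of definition of one of its members. Let $\pi:Y\to X$ be the disjoint union of these covers.

The coordinates of the tautological covector are integral over $\mathcal O_X$, so it is a section of $\pi^*\Omega_X$. Multiplication by it makes $\pi_*\mathcal O_Y(D)$ a reflexive Higgs sheaf with datum $b$, for every Weil divisor $D$.

If $n=2$, the trace splits $\pi_*\mathcal O_Y$ into two reflexive sheaves of rank one. It is therefore locally free.

If $\dim X=2$, all reflexive sheaves are locally free. Put $\delta=\det\pi_*\mathcal O_Y$ and let $R$ be the ramification divisor. Comparing lengths in codimension one gives $\det\pi_*\mathcal O_Y(D)=\delta(\pi_*D)$. The trace pairing identifies $\pi_*\mathcal O_Y(R)$ with $(\pi_*\mathcal O_Y)^\vee$, so $\mathcal O_X(-\pi_*R)=\delta^2$. Hence, as in [SWX], $\det\pi_*\mathcal O_Y(-kR)=\delta^{2k+1}$. ∎

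**Proposition 3.2.** *CN$(G,d)$ holds in cases (2) and (3) of Theorem A.*

*Proof.* Write $\mathfrak g=\mathfrak z\oplus\bigoplus_i\mathfrak{sl}_{n_i}$. A spectral datum consists of a $\mathfrak z$-valued one-form and a traceless $GL_{n_i}$ datum for each $i$. Write $n_i=m_ie_i$ with $m_i$ odd and $e_i$ a power of $2$, and set
$$G_i=\{(g,t)\in GL_{n_i}\times\mathbb G_m:\det g=t^{m_i}\}.$$
By Lemma 3.1, the $i$-th datum comes from a $G_i$-bundle with an $\mathfrak{sl}_{n_i}$-valued Higgs field.

The map $SL_{n_i}\times\mathbb G_m\to G_i$, $(g,z)\mapsto(zg,z^{e_i})$, is surjective with kernel $\{(z^{-1},z):z\in\mu_{e_i}\}$. Let $\iota_i:SL_{n_i}\to G$ be the natural map. Since $|\pi_0(Z(G))|$ is odd, $\iota_i(\mu_{e_i})$ lies in the torus $Z(G)^\circ$. So $\iota_i|_{\mu_{e_i}}$ extends to a cocharacter $\nu_i$ of $Z(G)^\circ$.

The maps $(g,z)\mapsto\iota_i(g)\nu_i(z)$ descend to the groups $G_i$. They give a homomorphism $\prod G_i\to G$ that induces the identity on each $\mathfrak{sl}_{n_i}$. Extend the structure group along it and add the central one-form. ∎

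## 4. Counterexamples on surfaces

Throughout this section, assume that $G$ has a simple factor not of type $A$, or that $|\pi_0(Z(G))|$ is even. We show that CN$(G,2)$ fails.

### 4.1. A self-dual representation

Two roots are *strongly orthogonal* if they are orthogonal and neither their sum nor their difference is a root.

**Lemma 4.1.** *There are pairwise strongly orthogonal roots $\beta_1,\dots,\beta_r$, with $r\ge1$, such that $\chi=\frac12\sum\beta_i$ is a character of $T$.*

*Proof.* If some factor is not of type $A$, the Dynkin diagram contains $B_2$, $G_2$ or $D_4$. In the corresponding subsystem make the following choice. For $G_2$, the simple root $\alpha_1$ is short.

| Subsystem | Roots $\beta_i$ | $\chi$ |
|---|---|---|
| $B_2$ | $e_1\pm e_2$ | $e_1$ |
| $G_2$ | $\alpha_1,\ 3\alpha_1+2\alpha_2$ | $2\alpha_1+\alpha_2$ |
| $D_4$ | $e_1\pm e_2,\ e_3\pm e_4$ | $e_1+e_3$ |

In each case $\chi$ is a root.

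Now suppose all factors are of type $A$. The character group of $Z(G)$ is $X^*(T)$ modulo the root lattice, and it has an element of order two. We can choose a representative $\chi$ with $2\chi=\sum_{\alpha\in I}\alpha$, where $I$ is a nonempty set of simple roots.

If a connected component of $I$ had more than one node, an end node $\alpha$ of that component would satisfy $\langle2\chi,\alpha^\vee\rangle=1$. This is impossible. So the roots in $I$ are pairwise nonadjacent, and hence strongly orthogonal. ∎

Let $s_i$ be the reflection in $\beta_i$. We have $\langle\chi,\beta_i^\vee\rangle=1$, so $s_1\cdots s_r\chi=-\chi$. Let $V$ be the irreducible representation of $G$ with extremal weight $\chi$. It is self-dual, so it carries a nondegenerate invariant bilinear form $(\ ,\ )$.

**Lemma 4.2.**

(a) *The form satisfies $(v,v')=(-1)^r(v',v)$.*

(b) *The only weights of $V$ on the line $\chi+\mathbb Q\beta_i$ are $\chi$ and $\chi-\beta_i$. Each has multiplicity one.*

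*Proof.* (a) By Schur's lemma the form is $\epsilon$-symmetric for some sign $\epsilon$. The $SL_2$-subgroups attached to the $\beta_i$ commute. So the product $n$ of the standard lifts of the $s_i$ satisfies $n^2=\prod\beta_i^\vee(-1)$. If $v$ spans $V_\chi$, then $nv$ spans $V_{-\chi}$, and
$$0\ne(v,nv)=(nv,n^2v)=(-1)^r\epsilon\,(v,nv).$$

(b) Let $\chi-c\beta_i$ be a weight. Roots are primitive in the root lattice, so $c\in\mathbb Z$. Extremal weights have maximal length, and $|\chi-c\beta_i|^2=|\chi|^2+c(c-1)|\beta_i|^2$. Hence $c\in\{0,1\}$. Both weights lie in $W\chi$. ∎

### 4.2. A Noether–Lefschetz lemma

The next lemma is a case of [RS]. We include the standard infinitesimal proof, because the linear system involved need not be very ample.

**Lemma 4.3.** *Let $Y_1$ be a smooth projective threefold and $f:Y_1\to\mathbb P^N$ a finite morphism. For $m\gg0$, let $Y$ be the preimage of a very general hypersurface of degree $m$. Then $\operatorname{Pic}Y_1\to\operatorname{Pic}Y$ is bijective.*

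*Proof.* The surface $Y$ is smooth and ample. By the Lefschetz theorem, restriction is bijective on $\operatorname{Pic}^0$, and injective with torsion-free cokernel on $H^2(-,\mathbb Z)$. So it suffices to show that the class $c\in H^1(\Omega_Y)$ of any line bundle comes from $H^1(\Omega_{Y_1})$.

Put $L=f^*\mathcal O(m)$, and let $\Lambda$ be the space of forms of degree $m$. For $m\gg0$ we have
$$H^2(\Omega_{Y_1}\otimes L^{-1})=H^1(K_{Y_1}\otimes L)=0.$$
By Castelnuovo–Mumford regularity of $f_*K_{Y_1}$, the map $\Lambda\otimes H^0(K_{Y_1}\otimes L)\to H^0(K_{Y_1}\otimes L^2)$ is onto for $m\gg0$. Hence $\Lambda\otimes H^0(K_Y)\to H^0(K_Y\otimes L)$ is onto.

Since $Y$ is very general, $c$ stays of type $(1,1)$ in every direction $v\in\Lambda$. By Griffiths' formula, $c$ is then orthogonal to $\partial(v\omega)$ for all $\omega\in H^0(K_Y)$. Here $\partial:H^0(K_Y\otimes L)\to H^1(K_Y\otimes T_Y)$ is the coboundary of the normal sequence. So $c$ annihilates the image of $\partial$.

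By Serre duality, $c$ is killed by the coboundary $H^1(\Omega_Y)\to H^2(L^{-1}|_Y)$ of the conormal sequence. It therefore lifts to $H^1(\Omega_{Y_1}|_Y)$, and then to $H^1(\Omega_{Y_1})$. ∎

### 4.3. The surface and the spectral datum

Choose the following.

- An elliptic curve $C_1$ with a nonzero one-form $\omega_1$. Let $\sigma_1$ act on $C_1\times\mathbb P^3$ by $-1$ on $C_1$ and by $\operatorname{diag}(1,1,-1,-1)$ on $\mathbb P^3$. Its fixed locus is nonempty of codimension three.
- A genus two curve $B$ with a quadratic differential $q$ having simple zeros. For $2\le i\le r$, let $C_i\to B$ be the double cover $\omega_i^2=q$, with involution $\sigma_i$. Near a ramification point there are coordinates $z$ on $B$ and $t$ on $C_i$ with $z=t^2$ and $\omega_i=t\,dz$.
- A basis $\{\zeta_j\}$ of $\bigcap_i\ker\beta_i\subset\mathfrak t$, and an abelian variety $J$ with a basis of one-forms $\{\rho_j\}$ indexed by the same set.

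Put
$$Y_0=(C_1\times\mathbb P^3)\times C_2\times\dots\times C_r\times J,\qquad \Gamma=\langle\sigma_1,\dots,\sigma_r\rangle,\qquad\sigma=\sigma_1\cdots\sigma_r.$$
Let $\pi:Y_0\to X_0=Y_0/\Gamma$ be the quotient map. The variety $X_0$ is smooth outside the image $\Sigma$ of the fixed locus of $\sigma_1$, which has codimension three. For $i\ge2$ let $R_i\subset Y_0$ be the fixed divisor of $\sigma_i$. Put $R=R_2+\dots+R_r$, so $R=0$ if $r=1$.

Over $X_0\setminus\Sigma$ consider the section
$$\lambda=\sum_i\beta_i^\vee\otimes\omega_i+\sum_j\zeta_j\otimes\rho_j$$
of $\mathfrak t\otimes\pi^*\Omega_{X_0}$. It satisfies $\sigma_i^*\lambda=s_i\lambda$.

The $\beta_i^\vee$ and $\zeta_j$ form a basis of $\mathfrak t$. Hence, for $0\ne\nu\in\mathfrak t^*$, the zero set of $\nu(\lambda)$ is $R_i$ if $\nu\in\mathbb C\beta_i$ for some $i\ge2$. Otherwise it is contained in $\bigcup_{i\ne j}R_i\cap R_j$.

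Embed $X_0$ in projective space. Cut it down to a threefold by general hyperplanes, and then to a surface $X$ by a very general hypersurface of large degree. Put $Y=\pi^{-1}(X)$. We claim the following.

**(S1)** The surface $X$ misses $\Sigma$. Both $X$ and $Y$ are smooth and connected. Moreover, $X$ is transverse to each $\pi(R_i)$, and $Y\cap R_i\cap R_j$ is finite for $i\ne j$.

**(S2)** Restriction $\operatorname{Pic}Y_0\to\operatorname{Pic}Y$ is bijective.

**(S3)** Let $\nu$ be a root or a nonzero difference of weights of $V$. Outside a finite subset of $Y$, the section $\nu(\lambda)$ of $\pi^*\Omega_X$ vanishes at $y$ if and only if $y\in R_i$ and $\nu\in\mathbb Q\beta_i$ for some $i\ge2$.

Statement (S1) follows from Bertini's theorem. Statement (S2) follows from the Lefschetz theorem and Lemma 4.3.

For (S3), consider one cut of a smooth $n$-dimensional base by a hypersurface $H=0$. A new zero at $y$ requires that $H(\pi y)=0$ and that $dH$ be proportional to the nonzero covector $\nu(\lambda)(y)$. These are $n$ independent linear conditions on $H$, while $y$ varies in dimension $n$. So a general cut creates only finitely many new zeros.

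By (F1) and (S3), $\lambda$ defines a generically regular spectral datum $b$ on $X$.

### 4.4. The obstruction

**Proposition 4.4.** *No $G$-Higgs bundle on $X$ has spectral datum $b$.*

*Proof.* Suppose $(E,\theta)$ does. Let $\mathcal V$ be the bundle associated with $V$. It carries the form $(\ ,\ )$, for which $\theta$ is skew-adjoint. Let
$$N=\ker\big(\pi^*\theta-\chi(\lambda):\ \pi^*\mathcal V\to\pi^*(\mathcal V\otimes\Omega_X)\big).$$
By (F2) and (S3), this saturated subsheaf has rank one. It is reflexive, and hence a line bundle.

The subsheaf $\sigma^*N\subset\pi^*\mathcal V$ is the eigenline for $\sigma^*\chi(\lambda)=-\chi(\lambda)$. The form on $\mathcal V$ gives a pairing
$$\Pi:N\otimes\sigma^*N\to\mathcal O_Y,\qquad \Pi_Q:N_Q\times N_{\sigma Q}\to\mathbb C.$$
By Lemma 4.2(a),
$$\Pi_{\sigma Q}(v',v)=(-1)^r\,\Pi_Q(v,v').\tag{1}$$

*Step 1: the divisor of $\Pi$ is $R|_Y$.* We may ignore finitely many points of $Y$. Analytically near any $x\in X$, the bundle $\mathcal V$ splits into $\theta$-stable summands indexed by the distinct joint eigenvalues at $x$. The form pairs the summands for opposite eigenvalues perfectly. Off $R$ the eigenvalue $\chi(\lambda)$ is simple by (S3), so $\Pi$ does not vanish there.

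Let $y$ be a general point of a component of $R_i\cap Y$, and put $x=\pi(y)$. By (S1) there are coordinates $(z,z')$ at $x$ such that $Y$ is given near $y$ by $t^2=z$, and $\omega_i=t\,dz$.

By (S3) and Lemma 4.2(b), the summand $\mathcal U$ for the eigenvalue $\chi(\lambda)(y)$ has rank two. Its eigenforms are $\sum_{j\ne i}\omega_j\pm\omega_i$. So the traceless part $\varphi$ of $\theta(\partial_z)|_{\mathcal U}$ has determinant $-z$. This determinant vanishes to first order, so $\varphi(x)\ne0$. In a suitable local basis, therefore,
$$\varphi=\begin{pmatrix}0&z\\1&0\end{pmatrix}.$$

The line $N$ is generated by the column $(t,1)^{\mathsf T}$. The line $\sigma^*N$ lies in the opposite summand $\pi^*\mathcal U^\vee$, and is generated by the row $(1,t)$. Their pairing is $2t$. This proves Step 1.

*Step 2: extension to $Y_0$.* By (S2), $N$ is the restriction of a line bundle $N_0$ on $Y_0$. By Step 1 and the injectivity in (S2), $N_0\otimes\sigma^*N_0\cong\mathcal O_{Y_0}(-R)$. This gives a pairing $\Pi^0:N_0\otimes\sigma^*N_0\to\mathcal O_{Y_0}$ with divisor $R$.

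Since $Y$ is projective and connected, we can scale $\Pi^0$ so that it restricts to $\Pi$. The transposed pairing $(v,v')\mapsto\Pi^0_{\sigma Q}(v',v)$ also has divisor $R$, so it is a constant multiple of $\Pi^0$. Restricting to $Y$ identifies the constant. Thus (1) holds for $\Pi^0$ on all of $Y_0$.

*Step 3: the sign.* The involution $\sigma$ has a fixed point $y_0\in Y_0$. Near $y_0$ the divisor $R$ has equation $t_2\cdots t_r$, with $\sigma^*t_i=-t_i$. Let $\psi$ generate $N_0$ near $y_0$. Then
$$\Pi^0_Q\big(\psi(Q),\psi(\sigma Q)\big)=u(Q)\,t_2\cdots t_r,\qquad u(y_0)\ne0.$$
By (1), replacing $Q$ by $\sigma Q$ multiplies the left side by $(-1)^r$. It multiplies $t_2\cdots t_r$ by $(-1)^{r-1}$. Hence $\sigma^*u=-u$, which forces $u(y_0)=0$. This is a contradiction. ∎

## 5. Proof of Theorem B

### 5.1. A triple plane

Define a rank two bundle $F$ on $\mathbb P^2$ by
$$0\to\mathcal O(-2)^2\to\mathcal O(-1)^4\to F\to0,$$
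where the first map has columns $(x_1,x_2,x_3,0)^{\mathsf T}$ and $(0,x_1,x_2,x_3)^{\mathsf T}$. Then $c_1(F)=0$, $c_2(F)=2$ and $F\cong F^\vee$.

The sequence gives $h^0(F(k))=0$ for $k\le0$, $h^1(F(k))=0$ for $k\ge0$, and $h^1(F(-1))=2$. By Serre duality, $h^1(F(k))$ equals $2$ for $k=-1,-2$ and is zero otherwise. Also $\chi(F(k))=(k+1)(k+2)-2$, where $\chi$ now denotes Euler characteristic.

Let $P=\operatorname{Proj}\operatorname{Sym}F$, with tautological class $\eta$, and let $h$ be the pullback of a line. Then
$$h^2\eta=1,\qquad h\eta^2=0,\qquad\eta^3=-2,\qquad K_P=-2\eta-3h.$$
The classes $h$ and $\eta+h$ embed $P$ in $\mathbb P^2\times\mathbb P^3$. So $\eta+h$ is nef and $3\eta+7h$ is very ample.

Let $Z\in|3\eta+7h|$ be very general. It is a smooth surface, given by a general section of the globally generated bundle $(\operatorname{Sym}^3F)(7)$. Among binary cubics, zero has codimension four and the cubes have codimension two. Hence $p:Z\to\mathbb P^2$ is finite of degree three, and is totally ramified over only finitely many points.

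On $Z$ we have
$$h^2=3,\qquad h\eta=7,\qquad\eta^2=-6,\qquad K_Z=\eta+4h.$$
Pushing forward the ideal sequence of $Z$ and splitting by the trace gives $p_*\mathcal O_Z=\mathcal O\oplus F(-7)$. Write $(k)$ for the twist by $kh$. Then $\chi(\mathcal O_Z)=29$, and
$$h^1(\mathcal O_Z(k))=\begin{cases}2&k=5,6,\\0&\text{otherwise,}\end{cases}\qquad h^2(\mathcal O_Z(k))=0\quad\text{for }k\ge6.\tag{2}$$

We use the classical Noether–Lefschetz theorem [Mo; Vo, Chapter 3]: if $Z$ is a very general member of a complete very ample linear system on a smooth projective threefold $P$, and $h^{2,0}(Z)>h^{2,0}(P)$, then $\operatorname{Pic}P\cong\operatorname{Pic}Z$. Here $h^{2,0}(Z)=28$ and $h^{2,0}(P)=0$. Therefore
$$\operatorname{Pic}Z=\mathbb Zh\oplus\mathbb Z\eta.$$

Let $S=\mathbb C[x_1,x_2,x_3]$ and $A=\bigoplus_{k\ge0}H^0(\mathcal O_Z(k))$. The ring $A$ is a normal graded domain. It is finite of rank three over $S$, and locally free away from the origin. Put $\hat S=\mathbb C[[x_1,x_2,x_3]]$. The completion $\hat A=A\otimes_S\hat S$ is a normal local domain. We show that it has no rank one maximal Cohen–Macaulay module.

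### 5.2. An inequality

Such a module need not be graded. The following lemma applies to all of them.

**Lemma 5.1.** *If $\hat A$ has a maximal Cohen–Macaulay module $M$ of rank one, then there is $L\in\operatorname{Pic}Z$ such that, for every $a\in\mathbb Z$,*
$$\sum_{k=a}^{a+4}h^1(L(k))\ \le\ \sum_{k<a}h^0(L(k))+\sum_{k\ge a+5}h^2(L(k)).\tag{3}$$

*Proof.* Let $\mathcal Y\to\operatorname{Spec}\hat A$ be the base change of the standard resolution $\operatorname{Spec}_Z\bigoplus_{k\ge0}\mathcal O_Z(k)\to\operatorname{Spec}A$. The scheme $\mathcal Y$ is regular and projective over $\hat A$. The ideal $I$ of the exceptional divisor $Z$ is ample, and $I^k/I^{k+1}=\mathcal O_Z(k)$. The complement $j:\mathcal Y^\circ\hookrightarrow\mathcal Y$ of $Z$ is the punctured spectrum of $\hat A$.

The module $M$ restricts to a line bundle on $\mathcal Y^\circ$, and $H^1(\mathcal Y^\circ,M)=H^2_{\mathfrak m}(M)=0$. Extend this restriction to a line bundle $\mathcal L$ on $\mathcal Y$. Put $L=\mathcal L|_Z$ and $\mathcal L_a=I^a\otimes\mathcal L$, so that $\mathcal L_k/\mathcal L_{k+1}=L(k)$. We examine the three terms of the exact sequence
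$$H^1(\mathcal L_a)\to H^1(\mathcal L_a/\mathcal L_{a+5})\to H^2(\mathcal L_{a+5}).$$

*The left term.* The map $j$ is affine, so $H^1(j_*j^*\mathcal L)=0$. Hence $H^1(\mathcal L_a)$ is a quotient of
$$H^0(j_*j^*\mathcal L/\mathcal L_a)=\varinjlim_{a'\to-\infty}H^0(\mathcal L_{a'}/\mathcal L_a).$$
Its dimension is therefore at most $\sum_{k<a}h^0(L(k))$.

*The right term.* We have $H^2(\mathcal L_{a'})=0$ for $a'\gg0$. So $\dim H^2(\mathcal L_{a+5})\le\sum_{k\ge a+5}h^2(L(k))$.

*The middle term.* By (2), $H^1(I^k/I^{k+1})=0$ for $1\le k\le4$. So $\operatorname{Pic}(5Z)\to\operatorname{Pic}Z$ is injective. The thickening $5Z$ retracts onto $Z$, and it follows that $\mathcal L_a|_{5Z}$ is the pullback of $L(a)$. Its direct image on $Z$ is $\bigoplus_{k=a}^{a+4}L(k)$. So the dimension of the middle term is the left side of (3). ∎

### 5.3. Every line bundle violates the inequality

The validity of (3) for all $a$ is unchanged by twisting $L$ by $h$. By Serre duality it is also unchanged by $L\mapsto K_Z-L$. So we may take $L=j\eta$, and we may replace $j$ by $1-j$. It remains to treat $j=0$ and $j\ge2$.

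**The case $j=0$.** Take $a=1$. By (2), the left side of (3) is $2$ and the right side is $1$.

**The case $j\ge2$.** Take $a=-j$. For $k<a$,
$$(j\eta+kh)\cdot(\eta+h)=j+10k<0,$$
so $h^0(L(k))=0$. For $k\ge a+5$,
$$(K_Z-j\eta-kh)\cdot h=7(1-j)+3(4-k)\le4(1-j)<0,$$
so $h^2(L(k))=0$. Thus the right side of (3) is zero. But Riemann–Roch gives
$$\chi(L(-j))=29-\tfrac12(17j^2+3j)\le-8,$$
so the left side is positive.

By Lemma 5.1, this proves Theorem B. ∎

## 6. Counterexamples on threefolds

### 6.1. One function suffices

Let $\mathcal C=\operatorname{Spec}A\to\mathbb A^3$, and let $\Delta\in S$ be the reduced equation of the branch curve of $p$. The derivations $\partial_i=\partial/\partial x_i$ extend to $\operatorname{Frac}A$. For $c\in\mathbb C^3$ write $\partial_c=\sum c_i\partial_i$.

**Lemma 6.1.** *Let $k\gg0$, let $g\in A_k$ be general, and put $f=\Delta g$. Then every $\partial_if$ lies in $A$. For $x$ outside a closed subset of $\mathbb A^3$ of codimension at least two, some $\partial_cf$ generates the fibre algebra $A\otimes_S\mathbb C(x)$.*

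*Proof.* Near a general point $x$ of a component of $\{\Delta=0\}$, use $t=\Delta$ as one of the coordinates. The cover consists of an unramified sheet and a double sheet $t=s^2$. On the double sheet
$$\partial_tf=g+\tfrac s2\,\partial_sg,$$
and the other partial derivatives are also regular. Off $\{\Delta=0\}$ the cover is étale. By normality, $\partial_if\in A$.

The fibre algebra at $x$ is $\mathbb C[s]/(s^2)\times\mathbb C$. If $g$ has image $(g_0+g_1s,\ g')$, then $\partial_tf$ has image $(g_0+\frac32g_1s,\ g')$. This element generates the algebra when $g_1\ne0$ and $g_0\ne g'$. For $k\gg0$, a general $g$ satisfies both conditions at a chosen point of each component, and hence on a dense open subset of it.

Now let $y\ne y'$ be points of $\mathcal C$ over the same $x$, with $\Delta(x)\ne0$. Their images in $Z$ are distinct. For $k\gg0$, sections of $\mathcal O_Z(k)$ have arbitrary 1-jets at any two distinct points. Multiplication by $\Delta$ is bijective on these jets. By Euler's identity, the 1-jet of $f$ as a section on $Z$ is equivalent to the differential of $f$ as a function on $\mathcal C$. So the linear map
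$$A_k\to T_x^*\mathbb A^3,\qquad g\mapsto df_y-df_{y'}$$
is surjective.

Its vanishing imposes three conditions on $g$, while the pairs $(y,y')$ modulo scaling form a two-dimensional family. So for general $g$ it vanishes for no pair. At each $x$ with $\Delta(x)\ne0$, a general $\partial_cf$ then separates the three points of the fibre. ∎

Fix such an $f$, and let $K=\operatorname{Frac}\hat S$.

**Proposition 6.2.** *Let $u\in\hat A$ have constant term $1$, and put $\ell_i=u^{-1}\partial_if$. There are no commuting matrices $\Theta_1,\Theta_2,\Theta_3\in M_3(\hat S)$ whose joint eigenvalues are the three $K$-conjugates of $(\ell_1,\ell_2,\ell_3)$.*

*Proof.* The double dual of $\bigwedge_S^3A$ is a free graded module of rank one. So there is a homogeneous map $\det:\bigwedge_S^3A\to S$ which is an isomorphism away from the origin. The homogeneous polynomial
$$J_c=\det\big(1\wedge\partial_cf\wedge(\partial_cf)^2\big)$$
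is nonzero at $x\ne0$ exactly when $\partial_cf$ generates the fibre algebra at $x$. Choose $c$ with $J_c\ne0$. By Lemma 6.1, $J_{c'}$ is coprime to $J_c$ for general $c'$.

Replacing $\partial_cf$ by $u^{-1}\partial_cf$ in this definition gives a power series $\hat J_c\in\hat S$ with lowest-order term $J_c$. So $\hat J_c$ and $\hat J_{c'}$ are coprime in $\hat S$. At each height one prime $\mathfrak p$ of $\hat S$, one of them is a unit. Therefore
$$\hat A_{\mathfrak p}=\hat S_{\mathfrak p}[\ell_1,\ell_2,\ell_3].\tag{4}$$

Suppose the $\Theta_i$ exist. By (4) their three joint eigenvalues are distinct, so they are simultaneously diagonalizable over $\bar K$. Hence $\ell_i\mapsto\Theta_i$ defines an action of the cubic field $\operatorname{Frac}\hat A$ on $K^3$.

By (4), $\hat A$ preserves each lattice $\hat S_{\mathfrak p}^3$. It therefore preserves their intersection $\hat S^3$. This makes $\hat S^3$ a maximal Cohen–Macaulay $\hat A$-module of rank one, contradicting §5. ∎

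### 6.2. Compactification

We use Kawamata's covering lemma in the following form [KMM, Theorem 1-1-1 and its proof].

> Let $D$ be a simple normal crossing divisor on a smooth projective variety $\bar U$, let $o\notin D$, and let $m\ge1$. There is a finite surjection $X\to\bar U$ from a smooth projective variety which is étale over $o$, and whose ramification indices over the components of $D$ are divisible by $m$.

The cover is branched only along $D$ and auxiliary general very ample divisors. Choosing the latter to miss $o$ gives the condition at $o$.

The fibre of $\mathcal C$ over $0$ is a single point. So $A\otimes_SS^h$ is a henselian local ring, where $S^h$ is the henselization of $S$ at $0$. Consequently there is a connected affine étale neighbourhood $(U,o)\to(\mathbb A^3,0)$ with units $u$ on $\mathcal C_U=\mathcal C\times_{\mathbb A^3}U$ and $u_0$ on $U$ such that
$$u^2=1-f^3,\qquad u_0^2=1-x_1^3,$$
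and both units equal $1$ above $o$. The variety $\mathcal C_U$ is normal and irreducible, of degree three over $U$.

The forms
$$\lambda_0=\frac{df}{u}=\sum_i\ell_i\,dx_i,\qquad\omega=\frac{dx_1}{u_0}$$
are pullbacks of the holomorphic form $dt/v$ on the elliptic curve $v^2=1-t^3$. A rational map to this curve is defined at all codimension one points of a normal variety. So both forms remain regular as differential forms in codimension one, on any normal model of a finite extension of their function fields.

Compactify $U$ to a smooth projective $\bar U$ with simple normal crossing boundary $D$. Let $X\to\bar U$ be a Kawamata cover with $m=6$, and choose $x\in X$ over $o$. Then $\hat{\mathcal O}_{X,x}=\hat S$. The form $\omega$ is holomorphic on $X$, and $\omega(x)=dx_1$.

Let $\pi:Y\to X$ be the normalization of $X$ in the compositum of $\mathbb C(X)$ with the Galois closure of $\mathbb C(\mathcal C_U)/\mathbb C(U)$. Let $\lambda_1,\lambda_2,\lambda_3$ be the conjugates of $\lambda_0$ on $Y$.

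These are regular sections of $\pi^*\Omega_X$. Over $U$, this holds because the $\ell_i$ are regular on $\mathcal C_U$. At the generic point of a divisor over $D$, the map $\pi$ is étale by Abhyankar's lemma, since the ramification indices of the Galois closure divide $6$. There $\pi^*\Omega_X=\Omega_Y$, and the $\lambda_j$ are regular forms. Normality of $Y$ now gives regularity everywhere.

The $\lambda_j$ are distinct by (4). They vanish above $x$, because the $\partial_if$ are homogeneous of positive degree.

**Proposition 6.3.** *If $\mathfrak g=\mathfrak{sl}_n\oplus\mathfrak g'$ with $n\ge3$, then the threefold $X$ carries a generically regular spectral datum that comes from no $G$-Higgs bundle.*

*Proof.* Consider the $n$ distinct forms
$$\lambda_1,\ \lambda_2,\ \lambda_3,\ \omega,\ 2\omega,\ \dots,\ (n-3)\omega.\tag{5}$$
Their average $\tau$ is Galois-invariant, so it is a holomorphic one-form on $X$. Define $\lambda$ as follows. Its $\mathfrak{sl}_n$-component is the diagonal matrix with entries (5), minus $\tau\cdot\mathrm{id}$. Its $\mathfrak g'$-component is $\zeta\otimes\omega$, with $\zeta$ a regular element of the Cartan subalgebra of $\mathfrak g'$. By (F1), $\lambda$ defines a generically regular spectral datum.

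Suppose a Higgs bundle has this datum. Trivialize it over $\hat S$, take the $\mathfrak{sl}_n$-component of the Higgs field, and add $\tau\cdot\mathrm{id}$. By (F2) we obtain $\sum\Theta_i\,dx_i$, where the $\Theta_i\in M_n(\hat S)$ commute and have joint eigenvalues (5).

Modulo the maximal ideal, $\Theta_1$ has eigenvalues $0,0,0,1,\dots,n-3$. By Hensel's lemma, the eigenvalue $0$ determines a free summand of $\hat S^n$ of rank three, stable under all the $\Theta_i$. The joint eigenvalues on this summand are $\lambda_1,\lambda_2,\lambda_3$. This contradicts Proposition 6.2. ∎

## 7. Proof of Theorem A

Case (1) is given by the Hitchin section. Cases (2) and (3) are Proposition 3.2.

Suppose $G$ has a factor not of type $A$, or $|\pi_0(Z(G))|$ is even. Then Proposition 4.4 and (F3) give generically regular counterexamples for all $d\ge2$. If $G$ has a factor of type $A_{n-1}$ with $n\ge3$, then Proposition 6.3 and (F3) give them for all $d\ge3$.

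Finally, suppose all factors are of type $A_1$. Then $\pi_0(Z(G))$ is a quotient of the centre of a product of copies of $SL_2$. So its order is odd only if $Z(G)$ is connected. This covers all cases. ∎
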